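\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dvol}{dV}
\newcommand{\cg}{\widetilde{g}}
\newcommand{\cu}{\widetilde{u}}
\newcommand{\cI}{\widetilde{I}}
\newcommand{\cDelta}{\widetilde{\Delta}}
\newcommand{\cRm}{\widetilde{\Rm}}
\newcommand{\cRic}{\widetilde{\Ric}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\bR}{\mathbb{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{A characterization of the GJMS operators and of $Q$-curvature}
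\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the GJMS operator of order $2k\le n+1$ is the only natural conformally invariant operator that reduces to $(-\Delta)^k$ on Ricci-flat $n$-manifolds, and that this range is sharp. We characterize $Q$-curvature and its integral in a similar way. This settles the uniqueness problem for the critical GJMS operator and $Q$-curvature posed in 2003. The same method gives an explicit Gauss--Bonnet formula for $Q$-curvature on every closed even-dimensional manifold, and an explicit Deser--Schwimmer decomposition of every conformal anomaly.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a Riemannian manifold with $n\ge3$, and let $\mE[w]$ denote its conformal densities of weight $w$. The \emph{GJMS operator} \cite{GJMS}
\[
P_{2k}\colon \mE\left[-\frac{n-2k}{2}\right]\to\mE\left[-\frac{n+2k}{2}\right]
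\]
is natural, conformally invariant, and has leading term $(-\Delta)^k$. It is defined for all $k$ if $n$ is odd, and for $k\le\frac n2$ if $n$ is even. In even dimensions it comes with Branson's \emph{$Q$-curvature} \cite{Branson95}, which satisfies
\[
e^{n\Upsilon}Q^{e^{2\Upsilon}g}=Q^g+P_n^g\Upsilon .
\]
Both objects are specified by a construction, and the properties just listed are far from determining them. For instance, the squared norm of the Weyl tensor can be added to $P_4$. In their work on the curved Ovsienko--Redou operators, Case, Lin, and Yuan \cite{CLY} found a large family of operators $D_{2j;\mI}$ that can be added to $P_{2k}$. These are formally self-adjoint by Case and Yan \cite{CaseYan} and Chern and Yan \cite{ChernYan}, so self-adjointness does not restore uniqueness.

A special feature of $P_{2k}$ is visible in Juhl's formula \cite{Juhl,FG13}: its building blocks can be written using only the Schouten tensor and its covariant derivatives. The problem list of the 2003 AIM workshop \cite{AIM} asks whether this feature characterizes $P_n$ and $Q$; see also Branson \cite{Branson05}. Case's recent survey \cite{Case} describes this classification as a longstanding conjecture. Our first purpose is to prove it, under a weaker hypothesis. Throughout, Ricci-flat manifolds need not be closed or complete, and natural objects do not depend on an orientation.

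\begin{theorem}\label{th:gjms}
Let $n\ge3$ and $2\le 2k\le n+1$. Let
\[
D\colon \mE\left[-\frac{n-2k}{2}\right]\to\mE\left[-\frac{n+2k}{2}\right]
\]
be a natural conformally invariant linear differential operator on $n$-manifolds. If $D=(-\Delta)^k$ on every Ricci-flat manifold, then $D=P_{2k}$. In particular, $D=P_{2k}$ if $D$ is the sum of $(-\Delta)^k$ and lower-order terms whose coefficients are built from the Schouten tensor and its covariant derivatives.

In all remaining cases where $P_{2k}$ exists, that is, for $n$ odd and $2k\ge n+3$, the first assertion is false.
\end{theorem}

A \emph{global conformal invariant} is a natural scalar $I$ of weight $-n$ whose integral over every closed $n$-manifold depends only on the conformal class.

\begin{theorem}\label{th:Q}
Let $n\ge4$ be even.
\begin{enumerate}
\item[(i)] Let $Q'$ be a natural scalar and $P'$ a natural linear operator with $e^{n\Upsilon}(Q')^{e^{2\Upsilon}g}=(Q')^g+(P')^g\Upsilon$. If $Q'=0$ and $P'=(-\Delta)^{n/2}$ on every Ricci-flat manifold, then $Q'=Q$. Also, no nonzero scalar conformal invariant of weight $-n$ is built from the Schouten tensor and its covariant derivatives.
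\item[(ii)] Let $I$ be a global conformal invariant. If every Ricci-flat metric solves the Euler--Lagrange equation of $\int I\dvol$, then $\int_M I\dvol$ is a universal linear combination of $\int_M Q\dvol$ and $\chi(M)$.
\end{enumerate}
\end{theorem}

Uniqueness statements like (ii), with Einstein metrics in place of Ricci-flat ones, were obtained for $n=6$ and $n=8$ by computing in a basis of invariants \cite{LPP,BR}.

Our second purpose is to make the relation between $Q$ and the other global conformal invariants explicit. In a monograph and a series of papers, Alexakis \cite{Alexakis} proved the conjecture of Deser and Schwimmer \cite{DS} that every global conformal invariant is the sum of a multiple of the Pfaffian, a scalar conformal invariant, and a divergence. His proof does not give a formula for the conformal invariant, even in the case of $Q$. Write
\[
\Pf_l:=\frac{1}{4^l\,l!}\,\delta^{a_1\cdots a_{2l}}_{b_1\cdots b_{2l}}\,R_{a_1a_2}{}^{b_1b_2}\cdots R_{a_{2l-1}a_{2l}}{}^{b_{2l-1}b_{2l}},
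\]
where $\delta^{a_1\cdots a_p}_{b_1\cdots b_p}=\det(\delta^{a_i}_{b_j})$, and $R_{ab}{}^{cd}=\delta_{ab}^{cd}$ on the unit sphere. Let $\cg$ be the Fefferman--Graham ambient metric, $\cDelta$ its Laplacian, and $|_{\mG}$ the restriction from the ambient space to $(M,g)$; see Section~\ref{sec:bg}.

\begin{theorem}\label{th:GB}
Every closed Riemannian manifold of dimension $n=2k\ge4$ satisfies
\[
(2\pi)^k(k-1)!\,\chi(M)=\int_M\Bigl(2^{1-k}Q+\sum_{l=2}^{k}(-2)^{l-k}(l-1)!\;\cDelta^{k-l}\Pf_l^{\cg}\big|_{\mG}\Bigr)\dvol .
\]
Each term of the sum is a scalar conformal invariant.
\end{theorem}

For Einstein manifolds this formula is due to Case, Khaitan, Lin, Tyrrell, and Yuan \cite{CKLTY}.

Theorem~\ref{th:GB} is an instance of a general rule. Let $n=2k$, and let $I$ be a natural scalar of weight $-n$, written in terms of the Riemann tensor. Evaluate the same expression on the product of the Poincar\'e metric $g_+$ of $g$ with the unit sphere $S^{m-1}$. The result is a polynomial in $m$, and we call its constant term $I_+$. The Poincar\'e space $X$ is a hypersurface of the ambient space, and a triangular elimination (Lemma~\ref{le:triangular}) gives
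\begin{equation}\label{eq:Iplus}
I_+=c+\sum_{l=1}^{k}I_l^{\cg}\big|_X ,
\end{equation}
where $c$ is a constant and $I_l$ is a scalar Riemannian invariant of weight $-2l$.

We call $I$ an \emph{anomaly} if the operator $\Upsilon\mapsto\partial_t|_{t=0}\,e^{nt\Upsilon}I^{e^{2t\Upsilon}g}$ is formally self-adjoint. This operator kills constants, so every anomaly is a global conformal invariant. An anomaly is \emph{trivial} if it is the conformal gradient of the integral of a natural scalar.

\begin{theorem}\label{th:DS}
Let $I$ be a global conformal invariant in dimension $n=2k\ge4$, and let $c$ and $I_l$ be as in \eqref{eq:Iplus}. Then
\begin{equation}\label{eq:DS}
I=\frac{(-1)^k\,c}{2^{n-1}\,k!\,(k-1)!}\,Q+\sum_{l=2}^{k}\frac{4^{l-k}\,(l-1)!}{(k-1)!\,(k-l)!}\,\cDelta^{k-l}I_l^{\cg}\big|_{\mG}+G,
\end{equation}
where $G$ is the divergence of a natural vector field. If $I$ is an anomaly, then $G$ is a trivial anomaly, with the primitive given by \eqref{eq:primitive} below.
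\end{theorem}

The existence of a decomposition modulo divergences is Alexakis' theorem. We do not use it, so we obtain a short independent proof. The decomposition modulo trivial anomalies was conjectured in \cite{DS} and \cite{Branson05}. Arguments for both statements by BRST cohomology appear in \cite{Boulanger,BFL}; the survey \cite{CaseGover} describes them as a sketch and an outline. What is new in Theorem~\ref{th:DS} is the formula and the method.

\subsection{Outline of the idea}

\subsubsection{The classical argument}

The usual way to control all conformal invariants is to show that each one has \emph{some} ambient formula. Bailey, Eastwood, and Graham \cite{BEG} did this for scalars by parabolic invariant theory, and Alexakis \cite{AlexakisOp} did it for operators under certain restrictions. We show instead that, for weight at least $-n-1$, a conformally invariant operator \emph{is its own} ambient formula. One writes it in terms of $g$, keeps all numerical coefficients, and replaces $g$ by $\cg$ (Theorem~\ref{th:lift}). Since $\cg$ is formally Ricci-flat, the operator is then determined by its values on Ricci-flat metrics.

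\subsubsection{The ``Evanesco'' charm}

To compare $g$ with $\cg$, we add $m$ dimensions to $M$ and then make them vanish.\footnote{Evanesco is a vanishing spell. The name is a nod to the Diffindo of \cite{ChernYan}.} Let $g_\rho$ be the family of metrics that defines $\cg$, and consider
\begin{equation}\label{eq:hm}
h_m:=g_{-|y|^2/2}+|dy|^2\qquad\text{on }M\times\bR^m\text{, for small }|y|^2.
\end{equation}
Any curvature expression of $h_m$ at $y=0$ is a polynomial in $m$, and its constant term is the same expression for $g$. If $\bR^m$ is Lorentzian, then $h_m$ is conformal to $\cg\times\bR^{m-2}$. If $\bR^m$ is Euclidean, then $h_m$ is conformal to $g_+\times S^{m-1}$. Finally, an expression that is conformally invariant in dimension $n$ remains invariant in dimension $n+m$ up to an error divisible by $m$. Setting $m=0$ removes both the error and the extra dimensions.

The ingredients have precedents. Continuation in the dimension is used in \cite{Branson95,DS,CLYcvi}. The disappearance of $O(m)$-symmetric directions at $m=0$ is the mechanism of Parisi--Sourlas reduction \cite{PS}. Warped products over a Poincar\'e space with a fiber of formal dimension appear in \cite{CaseChang}. Reading integrals over $M$ from logarithmic terms on $X$ is the technique of \cite{GZ,CaseYan}.

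\subsubsection{Notation and basic properties}

We use $\Delta=\dv\nabla$. A \emph{formula of degree $d$} in the functions $u=(u_1,u_2,\dots)$ is a linear combination, with constant coefficients, of complete contractions of tensors
\[
\nabla^{a_1}\Rm\otimes\dots\otimes\nabla^{a_q}\Rm\otimes\nabla^{b_1}u_{i_1}\otimes\dots\otimes\nabla^{b_p}u_{i_p},
\qquad \sum(a_i+2)+\sum b_j=d .
\]
Vector and tensor formulas are defined by leaving indices free, with the metric allowed on the free indices. A \emph{Ricci formula} is one in which every term has a factor $\nabla^a\Ric$.

A formula can be evaluated in every dimension and signature, and we identify two formulas if they always agree. Its value does not change if we take the product with a flat factor on which the functions do not depend. A scalar or operator on $n$-manifolds is \emph{natural} of weight $-d$ if it is given by a formula of degree $d$. For example, $P_2$ is given by $-\Delta u+\frac{n-2}{4(n-1)}Ru$. When we evaluate this formula in another dimension, the number $n$ stays fixed.

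Let $F$ be a formula of degree $d$ that is linear in each $u_i$. Fix weights $w_i$ and put $w=\sum w_i$. The laws for the conformal change of $\nabla$ and $\Rm$ do not involve the dimension, which enters only through traces of the identity. Hence, on $N$-manifolds,
\begin{equation}\label{eq:expand}
e^{(d-w)\Upsilon}F^{e^{2\Upsilon}g}(e^{w_i\Upsilon}u_i)=\widehat F^g(u,\Upsilon)+\sum_{j\ge1}(N-n)^jF_{(j)}^g(u,\Upsilon).
\end{equation}
Here $\widehat F$ and the finitely many $F_{(j)}$ are formulas of degree $d$. They do not depend on $N$, and they contain $\Upsilon$ only through its derivatives. If $\Upsilon$ is constant, then $\widehat F(u,\Upsilon)=F(u)$. Conformal invariance of $F$ on $n$-manifolds means that $\widehat F$ and $F$ agree in dimension $n$.

\section{Background}\label{sec:bg}

\subsection{Ambient spaces}

We recall what we need from \cite{FG}. The ambient metric of $(M^n,g)$ is
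\begin{equation}\label{eq:ambient}
\cg=2\rho\,d\tau^2+2\tau\,d\tau\,d\rho+\tau^2g_\rho\qquad\text{on }\bR_+\times M\times(-\epsilon,\epsilon),
\end{equation}
with $g_0=g$. The vector field $T=\tau\partial_\tau$ satisfies $\cRm(T,\cdot,\cdot,\cdot)=0$, and the components of $\cRic$ do not depend on $\tau$.

If $n$ is odd, then $\cRic=O(\rho^\infty)$, and all Taylor coefficients of $g_\rho$ are natural tensors of $g$. If $n$ is even, then $\cRic=O(\rho^{n/2-1})$. The coefficient of $\rho^{n/2-1}$ in the tangential components $\cRic_{ij}$ is trace-free, and up to a nonzero constant it is the \emph{obstruction tensor} $\mO$. In this case the Taylor coefficients of $g_\rho$ of order less than $\frac n2$ are natural, and so is the trace of the next one. If $g$ is Ricci-flat, one may take $g_\rho=g$.

We write $|_{\mG}$ for evaluation at $\tau=1$, $\rho=0$. If $F$ is a scalar formula without functions, of degree at most $n$ when $n$ is even, then $F^{\cg}|_{\mG}$ is a natural conformal invariant \cite[Chapter~9]{FG}.

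Let $v=(\det g_\rho/\det g)^{1/2}$, and let primes denote $\partial_\rho$. For $f=f(x,\rho)$,
\begin{equation}\label{eq:laplacian}
\tau^{2-\gamma}\,v\,\cDelta(\tau^\gamma f)=-2(\rho vf')'+(2\gamma+n)vf'+\gamma v'f+v\Delta_{g_\rho}f .
\end{equation}
The GJMS operators and $Q$-curvature are given by \cite{GJMS,FH}
\[
P_{2k}u=(-\cDelta)^k(\tau^{k-n/2}u)\big|_{\mG},\qquad Q=-(-\cDelta)^{n/2}\log\tau\,\big|_{\mG}.
\]
Thus $P_{2k}=(-\Delta)^k$ and $Q=0$ on Ricci-flat manifolds. The operators $P_{2k}$ are formally self-adjoint \cite{GZ}, so $Q$ is an anomaly.

For $\rho<0$ put $\rho=-r^2/2$ and $s=r\tau$. Then
\begin{equation}\label{eq:cone}
\cg=-ds^2+s^2g_+,\qquad g_+=r^{-2}\bigl(dr^2+g_{-r^2/2}\bigr),
\end{equation}
and $(X,g_+)$, with $X=\{s=1\}$, is the \emph{Poincar\'e space}. A conformal metric $e^{2\omega}g$ has the same Poincar\'e space. Its defining function is $e^{\varphi}r$, where $\varphi$ is smooth up to $r=0$, equals $\omega$ there, and depends smoothly on $\omega$ \cite[Chapter~4]{FG}.

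\begin{lemma}\label{le:ricci-ambient}
Let $F$ be a scalar Ricci formula, of degree at most $n$ if $n$ is even. Then $F^{\cg}(\cu)|_{\mG}=0$ for all functions $\cu_i=\tau^{w_i}u_i(x,\rho)$.

If $n$ is even and $E$ is a symmetric $2$-tensor Ricci formula of degree $n$ without functions, then $E^{\cg}_{ij}|_{\mG}$ is a constant multiple of $\mO_{ij}$.
\end{lemma}

\begin{proof}
This is clear for odd $n$, so let $n$ be even. The map $(\tau,x,\rho)\mapsto(\tau/\lambda,\lambda x,\lambda^2\rho)$ preserves the form \eqref{eq:ambient}. Give $\partial_x$ degree one and $\partial_\rho$ degree two, and give $\cRic_{ij}$, $\cRic_{i\rho}$, $\cRic_{\rho\rho}$ the degrees $2,3,4$. Then the value on $\mG$ of a scalar formula of degree $d$ is homogeneous of degree $d$. The same holds for the tangential components of a tensor formula.

In a Ricci formula, each monomial contains a component of $\cRic$ or a derivative of one. Among those of degree at most $n$, only $\partial_\rho^{n/2-1}\cRic_{ij}$ can be nonzero on $\mG$. It has degree exactly $n$, so its coefficient contains no derivatives. By $O(n)$-invariance it enters a scalar only through its trace, which is zero, and it enters $E_{ij}$ only through a multiple of itself.
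\end{proof}

\subsection{Identities between formulas}

The first lemma is a version of a lemma of Gilkey \cite{GilkeyBook}. For even $n$, let
\[
\Lambda^a_b:=\delta^{a\,a_1\cdots a_n}_{b\,b_1\cdots b_n}R_{a_1a_2}{}^{b_1b_2}\cdots R_{a_{n-1}a_n}{}^{b_{n-1}b_n}
\]
be the Lovelock tensor.

\begin{lemma}\label{le:stable}
Let $F$ be a formula of degree $d$ that vanishes on all Riemannian $n$-manifolds.
\begin{enumerate}
\item[(i)] If $F$ is scalar and $d\le n$, then $F=0$.
\item[(ii)] If $F$ is scalar and $d=n+1$ is even, then $F=p(u)\Pf_{d/2}$.
\item[(iii)] If $F$ is a symmetric $2$-tensor and $d=n$ is even, then $F=p(u)\Lambda$.
\end{enumerate}
Here $p(u)$ is a polynomial in the undifferentiated functions.
\end{lemma}

\begin{proof}
By complexification it suffices to treat Riemannian metrics, say in dimension $N>n$. Powers of linear forms span the polynomials. So, in normal coordinates, every finite jet of the data has the form
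\[
g=|dx|^2+\sum_\alpha t_\alpha\langle\xi_\alpha,x\rangle^{a_\alpha}\langle e_\alpha,dx\rangle^2,\qquad
u_i=u_i(0)+\sum_{\beta\in B_i} s_\beta\langle\eta_\beta,x\rangle^{b_\beta},
\]
with $a_\alpha\ge2$, $b_\beta\ge1$, and disjoint index sets $B_i$. The value of $F$ at $0$ is a polynomial in the $t_\alpha$ and $s_\beta$. It is homogeneous of degree $d$ when these have degrees $a_\alpha$ and $b_\beta$.

Fix a monomial. Its coefficient depends only on $u(0)$ and on the vectors $\xi_\alpha,e_\alpha,\eta_\beta$ attached to its variables. There are at most $d$ of these vectors. Suppose they lie in an $n$-dimensional subspace. Setting the other variables to zero then gives the product of an $n$-manifold with a flat factor, so the coefficient vanishes. This proves (i).

In case (iii) we consider the scalar $F(\eta,\eta)$ and add the vector $\eta$ to the list. In cases (ii) and (iii), a coefficient can then be nonzero only if there are $n+1$ vectors. This forces the monomial to be square-free, with all $a_\alpha=2$ and all $b_\beta=1$.

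We may take the vectors in $\bR^{n+1}$. The coefficient vanishes with their determinant and is invariant under reflections, so it is divisible by $\det^2$. It is linear in each $\eta_\beta$ and quadratic in each of the other vectors. Hence no $\eta_\beta$ occurs, and the coefficient is $\det^2$ times a polynomial in $u(0)$. This polynomial therefore determines $F$. Since $\Pf_{d/2}$ in case (ii), and $\Lambda$ in case (iii), is a nonzero formula that vanishes in dimension $n$, the result follows.
\end{proof}

\begin{lemma}\label{le:ideal}
Let $n\ge3$. A scalar or tensor formula that vanishes on all Ricci-flat $n$-manifolds agrees in dimension $n$ with a Ricci formula of the same degree.
\end{lemma}

\begin{proof}
Let $h$ be a polynomial solution of the linearization of $\Ric=0$ at the Euclidean metric. We first show that, after adding a Lie derivative of that metric, $h$ is tangent to a curve $g_t$ of Ricci-flat metrics near $0$. This follows from Gasqui's work \cite{Gasqui}, but here is a direct argument.

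Arrange that $h$ has no $dx_n$-components, and look for $g_t=dx_n^2+\gamma_t(x_n)$. Take the first and second fundamental forms $(\gamma,K)$ of $\{x_n=0\}$ for $|dx|^2+th$. Correct them by $n$ unknown functions: a conformal factor of $\gamma$, the entries $K_{a,n-1}$ with $a<n-1$, and a multiple of $\sum_{a<n-1}dx_a^2$ added to $K$. For small $t$, the Gauss and Codazzi constraints form a Cauchy--Kovalevskaya system in $x_{n-1}$ for these unknowns. Solve it with zero Cauchy data. Since $h$ satisfies the linearized constraints, the corrections are $O(t^2)$. Now solve the tangential equations $\Ric_{ab}=0$ in $x_n$ by the same theorem. The Bianchi identity propagates the constraints, and uniqueness gives $\partial_tg_t|_{t=0}=h$.

Let $F$ be the given formula. Suppose that each of its terms has at least $q$ curvature factors, and let $F_q$ be the sum of those with exactly $q$. Let $\mathcal V$ be the vector space of jets, of a sufficiently high fixed order, of linearized curvature tensors at $0\in\bR^n$. Regard $F_q$ as a polynomial on $\mathcal V$ and on the symmetric tensors $\partial^bu_i(0)$.

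The coefficient of $t^q$ in $F^{g_t}(u)=0$ shows that $F_q$ vanishes on the linear subspace of $\mathcal V$ where all derivatives of the linearized Ricci tensor vanish. So $F_q$ lies in the ideal generated by these linear functions. After averaging over $O(n)$ and applying Weyl's theorem on invariants, we find a Ricci formula $F'$ with $q$ curvature factors that agrees with $F_q$ as such a polynomial.

For an actual metric, the jet $(\nabla^a\Rm)$ differs from an element of $\mathcal V$ by terms at least quadratic in curvature. Also, $\nabla^bu_i$ differs from its symmetrization by terms containing curvature. Thus $F-F'$ agrees in dimension $n$ with a formula having at least $q+1$ curvature factors in each term. It still vanishes on Ricci-flat manifolds, so we may repeat the argument. The process ends because the degree bounds $q$.
\end{proof}

\section{Evanesco}

Everything rests on the following count.

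\begin{lemma}\label{le:count}
Let $\gamma_\sigma$ be metrics and $f_i(\cdot,\sigma)$ functions on a manifold $Z$, all depending smoothly on $\sigma$ near $0$. Evaluate a scalar formula $F$ on $Z\times\bR^m$, with the metric $\gamma_{|y|^2}+|dy|^2$ and the functions $f_i(z,|y|^2)$. Its value at $(z,0)$ is a polynomial in $m$ with coefficients smooth in $z$, and the constant term is $F^{\gamma_0}(f(\cdot,0))$. This polynomial does not depend on the signature of $\bR^m$.
\end{lemma}

\begin{proof}
In coordinates, $F$ is a linear combination of complete contractions of the inverse metric with partial derivatives of the metric and of the functions. Each contraction is a sum over all values of its indices. Group the terms according to the set of $y$-indices that occur in them.

At $y=0$ the inverse metric is block diagonal, and each term can be computed after setting the absent $y$-variables to zero. The data are also invariant under permutations of the $y$-variables. So the terms belonging to a set of $j$ indices add up to a function $c_j(z)$ that depends neither on the set nor on $m$. The value of $F$ is therefore the finite sum $\sum_j\binom mj c_j(z)$, and $c_0=F^{\gamma_0}(f(\cdot,0))$.

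Multiplying some of the $y$-variables by $\sqrt{-1}$ in the Taylor series at $y=0$ changes the signature and leaves the value of $F$ unchanged.
\end{proof}

\subsection{Evaluation on the ambient space}

\begin{theorem}\label{th:lift}
Let $F$ be a formula that defines a conformally invariant multilinear operator on $\mE[w_1]\otimes\dots\otimes\mE[w_p]$ in dimension $n$, where $p\ge0$. Assume one of the following:
\begin{enumerate}
\item[(a)] $F$ has degree at most $n+1$;
\item[(b)] $n$ is even, $w_1=w_2=0$, and $F=E(\nabla u_1,\nabla u_2)$ for a symmetric $2$-tensor formula $E$ of degree $n$ without functions.
\end{enumerate}
Then, for any extensions $\cu_i=\tau^{w_i}u_i(x,\rho)$ of the $u_i$,
\[
F^g(u)=F^{\cg}(\cu)\big|_{\mG}.
\]
\end{theorem}

\begin{proof}
The difference $\widehat F(u,\Upsilon)-F(u)$ vanishes in dimension $n$. We apply Lemma~\ref{le:stable} to it, or in case (b) to its coefficient tensor. The difference also vanishes in all dimensions when $\Upsilon$ is constant, so the polynomial $p$ in that lemma is zero. Hence $\widehat F=F$ as formulas.

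Let $m\ge2$ and $z\in\bR^{m-2}$. The metric $\cg+|dz|^2$ has dimension $n+m$. Apply \eqref{eq:expand} to it with $\Upsilon=-\log\tau$, and put $h=\tau^{-2}(\cg+|dz|^2)$. The flat factor can be dropped on the right-hand side, so at $\tau=1$
\begin{equation}\label{eq:poly}
F^{h}\bigl(u_i(x,\rho)\bigr)=F^{\cg}(\cu)+\sum_{j\ge1}m^jF_{(j)}^{\cg}(\cu,-\log\tau).
\end{equation}
This is a polynomial in $m$ with constant term $F^{\cg}(\cu)$.

Now introduce the coordinates
\[
y=(y_+,y_-,y'):=\Bigl(\frac1\tau,\;-\rho\tau-\frac{|z|^2}{2\tau},\;\frac z\tau\Bigr)
\]
and the Lorentzian form $|y|^2=2y_+y_-+|y'|^2$. Direct computation gives
\[
|y|^2=-2\rho,\qquad |dy|^2=\tau^{-2}\bigl(2\,d\tau\,d(\rho\tau)+|dz|^2\bigr).
\]
By \eqref{eq:ambient}, $h$ is therefore the metric $h_m$ of \eqref{eq:hm}, and the functions on the left of \eqref{eq:poly} are $u_i(x,-|y|^2/2)$.

These data are smooth near the whole light cone of $\bR^m$, including its vertex, and they are Lorentz invariant. The point $(\tau,\rho,z)=(1,0,0)$ is $y=(1,0,0)$, and boosts move it arbitrarily close to $y=0$. By continuity, the left-hand side of \eqref{eq:poly} at this point equals its value at $y=0$. By Lemma~\ref{le:count}, that value is a polynomial in $m$ with constant term $F^g(u)$. The two polynomials agree for all $m\ge2$, so their constant terms agree.
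\end{proof}

\subsection{Evaluation on the Poincar\'e space}

Evaluate a formula $F$ on $g_+\times S^{m-1}$, with functions pulled back from $X$. Split each contraction into its connected components, treating undifferentiated functions as coefficients. On a product, a connected component is the sum of its values on the two factors. Its value on the sphere is zero if it contains a covariant derivative, and is a polynomial in $m$ otherwise.

So the value of $F$ is a polynomial in $m$ whose coefficients are sums of formulas evaluated on $g_+$. As in the introduction, $F_+$ denotes its constant term. The same definition applies to a vector formula $Y$, whose value is tangent to $X$, and
\begin{equation}\label{eq:divplus}
(\dv Y)_+=\dv_{g_+}Y_+ .
\end{equation}

\begin{proposition}\label{pr:poincare}
If $F$ is a scalar formula of degree $d$ without functions, then
\[
(\widehat F)_+(\log r)=r^d\bigl(F^g+O(r)\bigr).
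\]
\end{proposition}

\begin{proof}
Take $\bR^m$ Euclidean, $m\ge2$, and put $r=|y|$. Then $h_m=r^2(g_++g_{S^{m-1}})$ for $r>0$. By \eqref{eq:expand} with $\Upsilon=\log r$ and $N=n+m$, the function $r^dF^{h_m}$ is a polynomial in $m$ with constant term $(\widehat F)_+(\log r)$.

Apply Lemma~\ref{le:count} with $Z$ a neighborhood of $M\times\{0\}$ in $M\times\bR$, and with the last $m-1$ of the $y$-variables. It shows that $F^{h_m}$ at $y=(r,0,\dots,0)$ is a polynomial in $m$ whose coefficients are smooth up to $r=0$. By the same lemma with $Z=M$, its constant term at $r=0$ is $F^g$.
\end{proof}

\section{The GJMS operators revisited}

\begin{theorem}\label{th:restriction}
Let $D$ be a natural conformally invariant scalar, or multilinear differential operator on densities, in dimension $n\ge3$. Suppose that $D$ has weight $-2k$ with $2k\le n+1$. If $D$ vanishes on every Ricci-flat manifold, then $D=0$.
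\end{theorem}

\begin{proof}
By Lemma~\ref{le:ideal}, $D$ is given by a Ricci formula $F$ of degree $2k$. Theorem~\ref{th:lift} and Lemma~\ref{le:ricci-ambient} give $F^g(u)=F^{\cg}(\cu)|_{\mG}=0$.
\end{proof}

Applying this to $D-P_{2k}$ proves the uniqueness assertions of Theorem~\ref{th:gjms}.

The theorem also applies to the curved Ovsienko--Redou operators $D_{2k}$ of \cite{CLY,ChernYan}. These act on $\mE[-\frac{n-2k}3]^{\otimes2}$ and are induced by
\[
\sum_{r+s+t=k}a_{r,s,t}\,\cDelta^r\bigl((\cDelta^s\cu_1)(\cDelta^t\cu_2)\bigr),
\]
with coefficients that are symmetric in $r,s,t$.

\begin{corollary}
For $2k\le n+1$, the operator $D_{2k}$ is the only natural conformally invariant operator on $\mE[-\frac{n-2k}3]^{\otimes2}$ of weight $-2k$ that equals $\sum a_{r,s,t}\Delta^r\bigl((\Delta^su_1)(\Delta^tu_2)\bigr)$ on Ricci-flat manifolds.
\end{corollary}

\begin{proof}
The operator $D_{2k}$ has this property by \eqref{eq:laplacian}. Uniqueness follows from Theorem~\ref{th:restriction}.
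\end{proof}

The transposes of $D_{2k}$ have the same property. In this range we thus recover the formal self-adjointness of $D_{2k}$ \cite{CaseYan,ChernYan} without any computation.

It remains to prove that the range in Theorem~\ref{th:gjms} is sharp.

\begin{lemma}\label{le:sharp}
Let $n=2l-1\ge3$ and $\cI:=\cDelta\Pf_l^{\cg}$. Then $\cI$ vanishes identically if $g$ is Ricci-flat, but $\mI:=\cI|_{\mG}$ is not the zero invariant.
\end{lemma}

\begin{proof}
If $g_\rho=g$, then $\cRm$ has only tangential components. There are only $n<2l$ tangential directions, so $\Pf_l^{\cg}=0$.

In general $T$ annihilates $\cRm$. Hence the double form $\cRm^{\,l}$, of bidegree $(n+1,n+1)$, is a multiple of $\iota_T\!\dvol_{\cg}\otimes\,\iota_T\!\dvol_{\cg}$. Since $|T|^2=2\rho\tau^2$, contraction gives
\[
\Pf_l^{\cg}=\kappa\,\tau^{-n-1}\rho\,\bigl(f+O(\rho)\bigr),\qquad
f:=\cRm^{\,l}(e_1,\dots,e_n,\partial_\rho;e_1,\dots,e_n,\partial_\rho)\big|_{\mG},
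\]
where $\kappa\ne0$ and $(e_i)$ is orthonormal. By \eqref{eq:laplacian}, $\mI=-(n+4)\kappa f$.

On $\mG$, the components $\widetilde R_{ijkl}$, $\widetilde R_{\rho jkl}$, $\widetilde R_{\rho jk\rho}$ are nonzero multiples of the Weyl, Cotton, and Bach tensors $W,C,B$ \cite[Chapter~6]{FG}. If $n=3$, then $W=0$ and $f$ is a nonzero multiple of $|C|^2$.

Let $n\ge5$ and $d=n-1$. Choose a metric whose Weyl tensor at a point is supported on $\bR^d\subset\bR^n$ and is diagonal on the planes $e_a\wedge e_b$, with eigenvalues
\[
K_{12}=(d-2)(d-3),\qquad K_{1a}=K_{2a}=-(d-3),\qquad K_{ab}=2
\]
for distinct $a,b\in\{3,\dots,d\}$. This tensor is trace-free. The number $\Pf_{l-1}(W)$ is the sum, over the perfect matchings of $\{1,\dots,d\}$, of the products of the corresponding $K_{ab}$. Each product has zero or two negative factors, so $\Pf_{l-1}(W)>0$.

The part of $f$ that depends on $B$ is a nonzero multiple of $B_{nn}\Pf_{l-1}(W)$. Adding $x_1^4(dx_n^2-dx_2^2)$ to the metric in normal coordinates changes $B_{nn}$ at the origin, and leaves $W$ and $C$ unchanged there. So $f$ is not always zero.
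\end{proof}

Let $n$ be odd and $2k\ge n+3$. Put $\ell=\frac{n+3}2$ and $j=k-\ell$. By \cite[Section~2]{CaseYan}, the ambient operator
\[
\sum_{r+s=j}\binom js\frac{\Gamma(\ell+r)\Gamma(\ell+s)}{\Gamma(\ell)^2}\,\cDelta^r\bigl(\cI\,\cDelta^s\cu\bigr)
\]
induces a conformally invariant operator $D_{2j;\mI}$ between the same density bundles as $P_{2k}$. Its leading term is a positive multiple of $\mI\Delta^j$. By Lemma~\ref{le:sharp} it is nonzero and vanishes on Ricci-flat manifolds. Thus $P_{2k}+D_{2j;\mI}$ is a counterexample to uniqueness, and the proof of Theorem~\ref{th:gjms} is complete.

\section{Uniqueness of $Q$-curvature}

We first prove Theorem~\ref{th:Q}(i). Applying the transformation law of $Q'$ twice gives $e^{n\Upsilon}(P')^{e^{2\Upsilon}g}=(P')^g$. Hence $P'=P_n$ by Theorem~\ref{th:gjms}. Then $Q'-Q$ is a scalar conformal invariant of weight $-n$ that vanishes on Ricci-flat manifolds, and it is zero by Theorem~\ref{th:restriction}. The same theorem gives the last assertion of (i).

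For part (ii) we characterize the obstruction tensor.

\begin{theorem}\label{th:obstruction}
Let $n\ge4$ be even. Let $E$ be a natural symmetric $2$-tensor on $n$-manifolds with $E^{e^{2\Upsilon}g}=e^{(2-n)\Upsilon}E^g$. If $E$ vanishes on every Ricci-flat manifold, then $E$ is a constant multiple of $\mO$.
\end{theorem}

\begin{proof}
By Lemma~\ref{le:ideal}, $E$ is given by a Ricci formula of degree $n$, which we may symmetrize. Apply Theorem~\ref{th:lift}(b) with functions independent of $\rho$. This gives $E^g_{ij}=E^{\cg}_{ij}|_{\mG}$, and Lemma~\ref{le:ricci-ambient} finishes the proof.
\end{proof}

Let $I$ be as in Theorem~\ref{th:Q}(ii). The metric gradient of the conformally invariant functional $\int I\dvol$ satisfies the hypotheses of Theorem~\ref{th:obstruction}, so it is a multiple of $\mO$. Graham and Hirachi \cite{GH} proved that the metric gradient of $\int Q\dvol$ is a nonzero multiple of $\mO$. Hence $\int(I-aQ)\dvol$ is independent of the metric for some constant $a$. By a theorem of Gilkey \cite{Gilkey}, a metric-independent integral of a natural scalar of weight $-n$ is a universal multiple of the Euler characteristic. This completes the proof of Theorem~\ref{th:Q}.

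\section{Decomposition of global invariants and anomalies}

In this section $n=2k\ge4$. We write $\equiv$ for equality on $M$ modulo the divergence of a natural vector field. For a function $\Phi$ on $X$ with a Laurent expansion in $r$, set
\[
\mH\Phi:=[r^n]\,(v\Phi),
\]
the coefficient of $r^n$ in $v\Phi$. Since $\dvol_{g_+}=r^{-n-1}v\,dr\dvol_g$, a vector field $Y=Y^r\partial_r+Y^\top$ satisfies
\[
r^{-n-1}v\dv_{g_+}Y=\partial_r\bigl(r^{-n-1}vY^r\bigr)+r^{-n-1}\dv_g(vY^\top).
\]
The derivative of a Laurent series has no $r^{-1}$ term. So, if $Y$ has a Laurent expansion,
\begin{equation}\label{eq:Hdiv}
\mH(\dv_{g_+}Y)=\dv_g\bigl([r^n]\,vY^\top\bigr).
\end{equation}

Formulas in $g_+$ and the derivatives of $\log r$ have such expansions. They are unchanged by the rescaling $(g,r)\mapsto(\lambda^2g,\lambda r)$. Thus, for such a scalar $\Phi$ and such a vector field $Y$, the expressions $\mH\Phi$ and $[r^n]\,vY^\top$ have degrees $n$ and $n-1$ in the jets of $g_\rho$, where $\partial_\rho$ has degree two. The coefficient of $\rho^k$ in $g_\rho$ can only enter the first of these, and only through its trace. Both expressions are therefore natural in $g$.

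\subsection{Decomposition modulo divergences}

The first step replaces $I$ by an anomaly; compare \cite{CLYcvi}.

\begin{lemma}\label{le:anomaly}
Every global conformal invariant $I$ differs from an anomaly by the divergence of a vector formula.
\end{lemma}

\begin{proof}
Let $\sum_{j\ge0}(N-n)^jS_j\Upsilon$ be the part of \eqref{eq:expand}, for $F=I$, that is linear in $\Upsilon$. On closed $N$-manifolds, the conformal gradient of $\int I\dvol$ is
\[
(N-n)I+\sum_{j\ge0}(N-n)^jS_j^*1 .
\]
It vanishes in dimension $n$, so $S_0^*1=0$ by Lemma~\ref{le:stable}(i). The gradient is thus $(N-n)A_N$, where
\[
A_N:=I+\sum_{j\ge1}(N-n)^{j-1}S_j^*1 .
\]
Each $S_j^*1$ is a divergence, because $S_j\Upsilon$ contains only derivatives of $\Upsilon$.

Let $L_N\Upsilon$ be the formula for $\partial_t|_{t=0}\,e^{nt\Upsilon}A_N^{e^{2t\Upsilon}g}$ in dimension $N$. It depends polynomially on $N$. For $N>n$ the scalar $A_N$ is a conformal gradient, so $L_N=L_N^*$ in dimension $N$. By Lemma~\ref{le:stable}(i) this is an identity of formulas. It is polynomial in $N$, so it also holds for $N=n$. Hence $A_n$ is an anomaly.
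\end{proof}

\begin{proposition}\label{pr:holographic}
Every global conformal invariant satisfies $I\equiv\mH I_+$.
\end{proposition}

\begin{proof}
By Lemma~\ref{le:anomaly}, \eqref{eq:divplus}, and \eqref{eq:Hdiv}, we may assume that $I$ is an anomaly. We first work in dimension $n$, and put $S\Upsilon=\partial_t|_{t=0}\,e^{nt\Upsilon}I^{e^{2t\Upsilon}g}$.

Integration by parts gives $S\Upsilon=\dv B(d\Upsilon)+d\Upsilon(\xi)$, with a natural differential operator $B$ and a natural vector field $\xi$. Then $S^*\Upsilon=\dv B^*(d\Upsilon)-\dv(\Upsilon\xi)$. From $S^*1=S1=0$ we get $\dv\xi=0$. Averaging $S$ and $S^*$ now gives
\[
S\Upsilon=\dv Z(\Upsilon),\qquad Z(\Upsilon):=\tfrac12(B+B^*)(d\Upsilon).
\]
Integrating along the path $e^{2t\Upsilon}g$, we find
\begin{equation}\label{eq:transgression}
\widehat I(\Upsilon)-I=\dv Y(\Upsilon),\qquad Y(\Upsilon):=\int_0^1e^{nt\Upsilon}Z^{e^{2t\Upsilon}g}(\Upsilon)\,dt .
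\end{equation}
The exponentials cancel by homogeneity, so $Y$ is given by a vector formula that contains only derivatives of $\Upsilon$. By Lemma~\ref{le:stable}(i), the first equation in \eqref{eq:transgression} is an identity of formulas.

Evaluate it on $g_+\times S^{m-1}$ with $\Upsilon=\log r$, and take the constant term in $m$. By Proposition~\ref{pr:poincare} and \eqref{eq:divplus},
\[
r^n\bigl(I^g+O(r)\bigr)-I_+=\dv_{g_+}Y_+(\log r).
\]
Now apply $\mH$ and use \eqref{eq:Hdiv}.
\end{proof}

Next we express $\mH I_+$ in ambient terms.

\begin{lemma}\label{le:triangular}
Every sum of scalar formulas of degree at most $n$ without functions, evaluated on $g_+$, has the form $c+\sum_{l=1}^kI_l^{\cg}|_X$, where $c$ is a constant and $I_l$ is a formula of degree $2l$.
\end{lemma}

\begin{proof}
Put $(W_+)_{ab}{}^{cd}:=(R_+)_{ab}{}^{cd}+\delta_{ab}^{cd}$. The curvature tensor of the cone \eqref{eq:cone} is $s^2W_+$, and it has no $\partial_s$-components. The Christoffel symbols of the cone are those of $g_+$ together with terms algebraic in $g_+$ and $s$. Hence, for any scalar formula $F$, the difference $F^{\cg}|_X-F^{g_+}$ is a sum of formulas of lower degree evaluated on $g_+$. The lemma follows by induction on the degree.
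\end{proof}

\begin{lemma}\label{le:raise}
Let $1\le l\le k$, and let $\cI=\tau^{-2l}f(x,\rho)$ be either a scalar formula evaluated on $\cg$, or $\cDelta\log\tau$. Then
\[
\mH\bigl(\cI|_X\bigr)\equiv\frac{4^{l-k}\,(l-1)!}{(k-1)!\,(k-l)!}\,\cDelta^{k-l}\cI\big|_{\mG}.
\]
Moreover, $\mH1\equiv\dfrac{(-1)^k}{2^{n-1}k!\,(k-1)!}\,Q$.
\end{lemma}

\begin{proof}
Put $j=k-l$. On $X$ we have $\tau=1/r$, so
\[
\mH\bigl(\cI|_X\bigr)=\bigl(-\tfrac12\bigr)^j[\rho^j](vf).
\]
For $j=0$ this is the claim. For $j\ge1$, take the coefficient of $\rho^{j-1}$ in \eqref{eq:laplacian}, with $\gamma=-2l$. The term $v\Delta_{g_\rho}f=\dv_g(vg_\rho^{-1}df)$ contributes a natural divergence. Since $-2j+2\gamma+n=\gamma$, the other terms contribute
\[
\gamma\,[\rho^{j-1}](vf)'=-2lj\,[\rho^j](vf).
\]
Thus $\mH(\cDelta\cI|_X)\equiv4lj\,\mH(\cI|_X)$, and iteration gives the first formula.

For the second, which is due to Graham and Zworski \cite{GZ} in integrated form, note that $\cDelta\log\tau=\tau^{-2}v'/v$. Therefore $\mH(\cDelta\log\tau|_X)=-2k\,\mH1$. Now use the first formula with $l=1$, together with $\cDelta^k\log\tau|_{\mG}=(-1)^{k-1}Q$.
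\end{proof}

Combining Proposition~\ref{pr:holographic} with \eqref{eq:Iplus} and Lemma~\ref{le:raise} gives \eqref{eq:DS} with $G\equiv0$. The term with $l=1$ drops out by Lemma~\ref{le:ricci-ambient}, because $I_1$ is a multiple of the scalar curvature.

For Theorem~\ref{th:GB} take $I=\Pf_k$, so that $\int_MI\dvol=(2\pi)^k\chi(M)$. By Lemma~\ref{le:pfaffian}, equation \eqref{eq:Iplus} holds with
\[
c=(-2)^kk!,\qquad I_l=(-2)^{k-l}(k-l)!\,\Pf_l .
\]
Substituting these into \eqref{eq:DS} and integrating proves Theorem~\ref{th:GB}.

\subsection{Decomposition modulo trivial anomalies}

Suppose that $I$ is an anomaly. Since $Q$ and the scalar conformal invariants of weight $-n$ are anomalies, so is the divergence $G$ in \eqref{eq:DS}. The next proposition therefore completes the proof of Theorem~\ref{th:DS}.

\begin{proposition}
Let $G=\dv\zeta$ be an anomaly, where $\zeta$ is a natural vector field of degree $n-1$. Let $\Omega(\Upsilon)$ be the formula that is given in dimension $n$ by
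\[
\Omega^g(\Upsilon)=-\int_0^1e^{nt\Upsilon}\,d\Upsilon\bigl(\zeta^{e^{2t\Upsilon}g}\bigr)\,dt .
\]
Then $G$ is the conformal gradient of $\int K\dvol$, where $K$ is the natural scalar
\begin{equation}\label{eq:primitive}
K:=\mH\bigl(\Omega_+(\log r)\bigr).
\end{equation}
\end{proposition}

\begin{proof}
The formula $\Omega$ has degree $n$ and contains only derivatives of $\Upsilon$, so $K$ is natural. On a closed $n$-manifold, with $g_t=e^{2t\Upsilon}g$,
\[
\int\Omega^g(\Upsilon)\dvol_g=\int_0^1\!\!\int\Upsilon\,G^{g_t}\dvol_{g_t}dt .
\]
The linearization of $G$ is formally self-adjoint. So the derivative of this expression with respect to $\Upsilon$, in the direction $\phi$, is
\[
\int_0^1\frac{d}{dt}\Bigl(t\int\phi\,G^{g_t}\dvol_{g_t}\Bigr)dt=\int\phi\,\widehat G^g(\Upsilon)\dvol_g .
\]
Moving all derivatives off $\phi$ in the linearization of $\Omega$, we conclude that
\begin{equation}\label{eq:WZ}
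\partial_\varepsilon|_{\varepsilon=0}\,\Omega(\Upsilon+\varepsilon\phi)=\phi\,\widehat G(\Upsilon)+\dv Y(\Upsilon,\phi)
\end{equation}
in dimension $n$, where the vector formula $Y$ contains $\Upsilon$ only through its derivatives. By Lemma~\ref{le:stable}(i), this is an identity of formulas.

Let $M$ be closed. Then $\int_M\mH\Phi\dvol_g$ is the coefficient of $\log(1/\delta)$ in $\int_{\{\delta<r<r_0\}}\Phi\dvol_{g_+}$ as $\delta\to0$. It does not depend on the defining function, because the region between $\{r=\delta\}$ and $\{e^\varphi r=\delta\}$ contributes only powers of $\delta$.

Let $e^{\varphi_\varepsilon}r$ be the defining function of $e^{2\varepsilon\omega}g$. Then
\[
\int_MK^{e^{2\varepsilon\omega}g}\dvol_{e^{2\varepsilon\omega}g}=\int_M\mH\bigl(\Omega_+(\log r+\varphi_\varepsilon)\bigr)\dvol_g .
\]
Differentiate at $\varepsilon=0$, and put $\phi=\partial_\varepsilon\varphi_\varepsilon|_{\varepsilon=0}=\omega+O(r)$. By \eqref{eq:WZ}, \eqref{eq:Hdiv}, and Proposition~\ref{pr:poincare}, the derivative is
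\[
\int_M\mH\bigl(\phi\,(\widehat G)_+(\log r)\bigr)\dvol_g=\int_M\omega\,G^g\dvol_g .\qedhere
\]
\end{proof}

As a consequence, determinant quotients have the shape predicted by Branson \cite{Branson05} in every even dimension.

\begin{corollary}
Let $n\ge4$ be even and $1\le j<\frac n2$. There are a constant $a$, a scalar conformal invariant $L$, and a natural scalar $K$ with the following property. If $P_{2j}^g$ is positive on a closed $n$-manifold and $\widehat g=e^{2\Upsilon}g$, then
\[
\log\frac{\det P_{2j}^{\widehat g}}{\det P_{2j}^g}
=\int_M\Upsilon\bigl(aP_n\Upsilon+2aQ+L\bigr)\dvol_g+\int_MK^{\widehat g}\dvol_{\widehat g}-\int_MK^g\dvol_g .
\]
\end{corollary}

\begin{proof}
Where $P_{2j}$ is positive, the conformal gradient of $\log\det P_{2j}$ is a natural scalar of weight $-n$ \cite{BO}. Its linearization is formally self-adjoint for all metrics near the round sphere. This condition is polynomial in the jets of the metric, so the scalar is an anomaly. Decompose it by Theorem~\ref{th:DS} and integrate along $e^{2t\Upsilon}g$.
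\end{proof}

\appendix
\section{A combinatorial identity}

\begin{lemma}\label{le:pfaffian}
If $n=2k$, then
\[
(\Pf_k)_+=\sum_{l=0}^k(-2)^{k-l}(k-l)!\,\Pf_l^{\cg}\big|_X ,
\]
where $\Pf_0=1$.
\end{lemma}

\begin{proof}
We use two elementary facts. First, the series $\sum_l\Pf_l\,x^l$ is multiplicative under Riemannian products. Second, if $R_{ab}{}^{cd}=W_{ab}{}^{cd}+\kappa\,\delta_{ab}^{cd}$ in dimension $N\ge2p$, then contracting the Kronecker symbols gives
\[
\Pf_p(R)=\sum_{l=0}^p\frac{(N-2l)!}{(N-2p)!}\,\frac{\kappa^{p-l}}{2^{p-l}(p-l)!}\,\Pf_l(W).
\]
In particular,
\[
\Pf_i(S^{m-1})=\frac{(m-1)(m-2)\cdots(m-2i)}{2^i\,i!},
\]
whose value at $m=0$ is $(2i)!/(2^ii!)$.

For $g_+$ we take $N=2k+1$, $\kappa=-1$, and $W=W_+$, and we note that $\Pf_l(W_+)=\Pf_l^{\cg}|_X$. With $j=k-l$, the coefficient of $\Pf_l(W_+)$ in $(\Pf_k)_+$ is
\begin{align*}
\sum_{i=0}^j\frac{(2j+1)!}{(2i+1)!}\,\frac{(-1)^{j-i}}{2^{j-i}(j-i)!}\,\frac{(2i)!}{2^i\,i!}
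&=\frac{(-1)^j(2j+1)!}{2^j\,j!}\sum_{i=0}^j\binom ji\frac{(-1)^i}{2i+1}\\
&=\frac{(-1)^j(2j+1)!}{2^j\,j!}\int_0^1(1-x^2)^j\,dx .
\end{align*}
The integral equals $4^j(j!)^2/(2j+1)!$, so the coefficient is $(-2)^jj!$.
\end{proof}

\end{document}
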